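\documentclass[DIV=12,numbers=enddot,leqno]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newenvironment{numpar}[1]{\par\medskip\noindent\refstepcounter{thm}\textbf{\thethm. #1}\ }{\par\medskip}
\newlist{alphanumerate}{enumerate}{1}
\setlist[alphanumerate]{label=\textup{(\alph*)},itemsep=2pt}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IP}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\wk}{\widetilde k}
\newcommand{\wK}{\widetilde K}
\newcommand{\dd}{\mathrm d}
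\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\nrd}{nrd}

\title{Stably rational varieties without Galois parametrisations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract. --- }We construct smooth projective complex varieties that are stably rational, but not birational to the quotient of any rational variety by a finite group. In particular, they have no unirational parametrisation of degree~$2$. The same varieties show that the fibering genus of stably rational varieties is unbounded. They are families of tori over $\IP^1$ whose character lattices are stably free ideals in a definite quaternion order.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:Intro}

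A complex variety $X$ of dimension $n$ is unirational if it has a \emph{parametrisation}, that is, a dominant rational map $\IP^n\dashrightarrow X$. It is rational if there is a parametrisation of degree~$1$. In between lies stable rationality, which asks for $X\times\IP^m$ to be rational for some $m$. Beauville, Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer \cite{BCSS} showed that stably rational varieties can be irrational. In this paper we'll ask how good a parametrisation of a stably rational variety one can still hope for.

\begin{numpar}{Galois parametrisations.}\label{par:Galois}
After degree~$1$, the best case is degree~$2$. This is what happens for smooth cubic hypersurfaces, among which Tschinkel and Zhang \cite{TZ} have recently found stably rational ones in every dimension $\geqslant3$. A parametrisation of degree~$2$ exhibits $X$, up to birational equivalence, as the quotient of a rational variety by an involution. More generally, call a parametrisation \emph{Galois} if the field extension $\IC(\IP^n)/\IC(X)$ is Galois. Then $X$ has a Galois parametrisation if and only if it is birational to the quotient of a rational variety by a finite group. We are led to the following question.
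\begin{itemize}
\item[$(\boxtimes)$] \itshape Does every stably rational variety have a parametrisation of degree~$2$? If not, does it at least have a Galois parametrisation?
\end{itemize}
The usual lower bounds for degrees of parametrisations come from divisibility. Koll\'ar \cite{Kollar} obtained such bounds by reduction to positive characteristic, and they have since been studied through the \emph{torsion order}, an integer that divides the degree of every parametrisation \cite{CL,Schreieder}. But the torsion order of a stably rational variety is~$1$, so it can't help with~$(\boxtimes)$. As far as we know, no stably rational variety without a parametrisation of degree~$2$ has been exhibited before.

Our main result answers both parts of $(\boxtimes)$ in the negative. Recall that $Y$ is \emph{ruled} if it is birational to a product $Z\times\IP^1$.
\end{numpar}

\begin{thm}[see Theorem~\ref{thm:Main}]\label{thm:MainIntro}
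There exists a smooth projective stably rational complex variety $X$ with the following property. Let $Y\dashrightarrow X$ be a dominant generically finite rational map, where $Y$ is ruled and rationally connected. Then $\IC(Y)/\IC(X)$ is not Galois, and the Galois group of its Galois closure is not nilpotent.

In particular, $X$ is not birational to the quotient of a rational variety by a finite group, and every parametrisation of $X$ has degree at least~$3$.
\end{thm}

\begin{rem}\label{rem:Pukhlikov}
The closest earlier result is due to Pukhlikov \cite{Pukhlikov}. He proved that a general hypersurface of degree $n+1$ in $\IP^{n+1}$, for $n\geqslant5$, has no non-trivial rationally connected Galois cover with abelian Galois group. His proof plays the Riemann--Hurwitz formula against a bound on the singularities of the branch divisor, and we borrow this idea. For Pukhlikov, the result is evidence that these hypersurfaces have no non-trivial rationally connected covers at all, and so aren't even unirational. Our task is to make such a bound coexist with stable rationality. For other recent work on small degrees, see Diller--Ji--Riedl \cite{DJR} on multisections of conic bundles and Yang--Yu--Zhu \cite{YYZ} on irrational varieties with parametrisations of coprime degrees.
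\end{rem}

\begin{numpar}{Fibrations in curves.}
The \emph{fibering genus} of $X$ is the smallest $g$ for which there is a dominant rational map $X\dashrightarrow Z$ whose general fibre is an irreducible curve of geometric genus $g$. It vanishes for ruled varieties and for conic bundles. Chen, Church, Ji, and Stapleton \cite{CCJS} used Koll\'ar's method to show that it can be arbitrarily large for Fano hypersurfaces; see \cite{CM} for a survey of such invariants. Our construction shows that stable rationality doesn't bound it either.
\end{numpar}

\begin{thm}[see Theorem~\ref{thm:Fibrations}]\label{thm:GenusIntro}
For every $g\geqslant0$, the variety $X$ in Theorem~\ref{thm:MainIntro} can be chosen to have fibering genus greater than~$g$.
\end{thm}

\begin{numpar}{Families of tori.}
Let us explain where $X$ comes from. It is birationally fibred over $\IP^1$, and its generic fibre is a torus $T$ over $\IC(t)$, split by a generalised quaternion group $G$. The character lattice $M$ of $T$ is a \emph{stably free} ideal in a quotient $\Lambda$ of $\IZ[G]$. This makes $T$, and hence $X$, stably rational.

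Since $\Lambda$ is a totally definite quaternion order, stably free ideals need not be free \cite{Swan,Vigneras}. There are in fact so many of them that we can find one for which every matrix coefficient $g\mapsto\lambda(gy)$, with $y\in M$ and $\lambda\in M^\vee$ nonzero, takes a large value somewhere. Newton polytopes of functions on $T$ are $G$-invariant, so they must be wide in every direction before they can contain a nonzero lattice point. We'll use the Cartier operator to turn this into a bound on the singularities of all divisors on $T$. The outcome is the following statement, from which the theorems above will be deduced.
\end{numpar}

\begin{thm}[see Proposition~\ref{prop:Form}]\label{thm:FormIntro}
For every prime divisor $D$ on $T$, there is a nonzero rational $N$-canonical form on $X$, for some $N\geqslant1$, that has a pole of order at most $N/2$ along $D$ and no other pole on any smooth model of $X$.
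\end{thm}

\begin{rem}
We don't prove that the minimal degree of a parametrisation is unbounded among stably rational varieties. Our argument only sees branch divisors over which \emph{every} sheet ramifies, and so it doesn't exclude non-Galois covers of degree~$3$. Also, ``nilpotent'' can't be replaced by ``solvable'' for our examples (Remark~\ref{rem:Solvable}). Finally, their dimension is very large, and we've made no attempt to reduce it.
\end{rem}

\begin{numpar}{Notation and conventions.}
Varieties are irreducible. A \emph{function field} is a finitely generated extension of $\IC$; we call it ruled, uniruled, or rationally connected if its smooth projective models are. A \emph{divisorial valuation} is a valuation $\ord_E$, where $E$ is a prime divisor on a smooth model. In particular, its value group is $\IZ$. When we \emph{extend} a valuation to a finite field extension, we don't rescale it, so the extension may take non-integral values.

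For a lattice $M$ we write $M^\vee=\Hom(M,\IZ)$. The monomial in a group algebra that corresponds to $y\in M$ is denoted $x^y$. If $f=\sum f_yx^y$ is nonzero, its Newton polytope $\Newt(f)\subseteq M\otimes\IR$ is the convex hull of all $y$ with $f_y\neq0$.
\end{numpar}

\begin{numpar}{Leitfaden.}
The lattice $M$ is constructed in \S\ref{sec:Lattices}; a reader who accepts Proposition~\ref{prop:Lattice} can skip \S\ref{subsec:Counting}. In \S\ref{sec:Tori} we'll define $X$, show that it is stably rational, and sort its divisorial valuations into three kinds. The heart of the paper is \S\ref{sec:Form}, where we'll prove Theorem~\ref{thm:FormIntro}. Theorems~\ref{thm:MainIntro} and~\ref{thm:GenusIntro} follow in \S\ref{sec:Proofs}.
\end{numpar}

\section{Lattices without small matrix coefficients}\label{sec:Lattices}

In this section we'll construct the character lattice of our torus. The result is stated in \S\ref{subsec:Definitions} and proved by a counting argument in \S\ref{subsec:Counting}.

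\subsection{Definitions and first properties}\label{subsec:Definitions}

\begin{numpar}{A quaternion order.}\label{par:Order}
Let $p$ be an odd prime, $\zeta$ a primitive $p$\textsuperscript{th} root of unity, $\Oo=\IZ[\zeta]$, and $F=\IQ(\zeta+\zeta^{-1})$. Consider the ring
\begin{equation*}
\Lambda\coloneqq\Oo\oplus\Oo j\,,\qquad\text{where $j^2=-1$ and $jz=\overline zj$ for $z\in\Oo$}\,.
\end{equation*}
It is an order in a totally definite quaternion algebra over $F$. Its reduced discriminant is the relative discriminant of $\IQ(\zeta)/F$, that is, the unique prime $\mathfrak p$ of $F$ above $p$. The set
\begin{equation*}
G\coloneqq\bigl\{\pm\zeta^i,\ \pm\zeta^ij\ \big|\ 0\leqslant i<p\bigr\}
\end{equation*}
is a subgroup of $\Lambda^\times$ of order $4p$. It contains the $\IZ$-basis $\mathcal B\coloneqq\{\zeta^i,\zeta^ij\mid 1\leqslant i<p\}$ of $\Lambda$.

A left $\Lambda$-module $M$ will be called a \emph{stably free ideal} if $M\oplus\Lambda^r\cong\Lambda^{r+1}$ for some $r\geqslant0$. Such an $M$ is a $G$-lattice of rank $d\coloneqq 2p-2$, and $M\otimes\IQ\cong\Lambda\otimes\IQ$.
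\end{numpar}

\begin{lem}\label{lem:Basic}
Let $M$ be a stably free ideal.
\begin{alphanumerate}
\item The rational representation $M\otimes\IQ$ of $G$ is irreducible.\label{enum:Irreducible}
\item For every $g\neq1$ in $G$, the endomorphism $g-1$ of $M\otimes\IQ$ is invertible.\label{enum:FixedPointFree}
\item Every $g\in G$ has determinant $1$ on $M$.\label{enum:Determinant}
\item The coinvariants $(M^\vee)_G$ vanish.\label{enum:Coinvariants}
\end{alphanumerate}
\end{lem}
\begin{proof}
Parts \ref{enum:Irreducible} and \ref{enum:FixedPointFree} hold because $\Lambda\otimes\IQ$ is a division algebra spanned by $G$. For the same reason, an element $g\neq\pm1$ has no real eigenvalue. Since $d$ is even, this proves \ref{enum:Determinant}. The group in \ref{enum:Coinvariants} is killed by $2$, as $-1\in G$, and by $p$, as $1+\zeta+\dots+\zeta^{p-1}=0$.
\end{proof}

\begin{defi}
The \emph{spread} of a stably free ideal $M$ is the integer
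\begin{equation*}
\mu(M)\coloneqq\min_{\substack{0\neq y\in M\\ 0\neq\lambda\in M^\vee}}\ \max_{g\in G}\lambda(gy)\,.
\end{equation*}
Since $-1\in G$, we could equally well take the maximum of $\lvert\lambda(gy)\rvert$.
\end{defi}

\begin{prop}\label{prop:Lattice}
Let $\mu$ be a positive integer. For all sufficiently large primes $p$, there exists a stably free ideal $M$ with $\mu(M)\geqslant\mu$.
\end{prop}

\subsection{Counting stably free ideals}\label{subsec:Counting}

Up to factors that are exponential in $p$, we'll see that there are at least $p^{3p/4}$ stably free ideals, of which at most $p^{p/2}$ have small spread.

\begin{numpar}{The stable mass formula.}\label{par:Mass}
Let $F$ be any totally real field, with ring of integers $R$, degree $\nu$, discriminant $d_F$, and class number $h_F$. Let $\Lambda$ be an $R$-order in a totally definite quaternion algebra over $F$ whose reduced discriminant is a prime $\mathfrak p$. The \emph{mass} of a set of isomorphism classes of locally principal $\Lambda$-ideals $I$ is the sum of the numbers $[\operatorname{Aut}_\Lambda(I):R^\times]^{-1}$. Eichler's mass formula says that the set of all classes has mass
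\begin{equation*}
\frac{2\zeta_F(2)}{(2\pi)^{2\nu}}\,d_F^{3/2}\,h_F\,(\mathrm N\mathfrak p\pm1)\,,
\end{equation*}
where the sign depends on whether the algebra splits at $\mathfrak p$; see \cite[Chapter~26]{Voight}. By a theorem of Fr\"ohlich, the stable isomorphism classes of such ideals are in bijection with the finite group
\begin{equation*}
F_{>0}^\times\big\backslash\widehat F^\times\big/\nrd\bigl(\widehat\Lambda^\times\bigr)\,,
\end{equation*}
where $\widehat F$ denotes the finite adeles. Finally, all stable isomorphism classes have the same mass. For the last two statements, see \cite[\S3 and \S5]{SV}.
\end{numpar}

\begin{lem}\label{lem:Many}
In the situation of \ref{par:Order}, the number of isomorphism classes of stably free ideals is at least
\begin{equation*}
p^{3(p-3)/4}\,(8\pi^2)^{-(p-1)/2}\,.
\end{equation*}
\end{lem}
\begin{proof}
At every prime other than $\mathfrak p$ the order $\Lambda$ is maximal, so the reduced norm is surjective on local units. At $\mathfrak p$ its image contains the squares of units, which have index $2$. Hence the group in \ref{par:Mass} has order at most $2^{\nu+1}h_F$. The number of classes in a set is at least its mass. So the number of stably free ideals is at least $d_F^{3/2}\,2^{-\nu}(2\pi)^{-2\nu}$. It remains to insert $\nu=(p-1)/2$ and $d_F=p^{(p-3)/2}$.
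\end{proof}

For the upper bound, we need to count submodules.

\begin{lem}\label{lem:Submodules}
Let $Q$ be a finite quotient of a projective $\Oo$-module of rank $2$. Then $Q$ has at most $4^{\log_p\lvert Q\rvert}\lvert Q\rvert^{1/2}$ submodules.
\end{lem}
\begin{proof}
Both sides are multiplicative in the primary decomposition. So we may assume that $Q$ is supported at a single prime $\mathfrak q$ and has length $l\geqslant1$. Let $q=\lvert\Oo/\mathfrak q\rvert$. The module $\Oo_{\mathfrak q}^2$ has $1+q+\dots+q^i\leqslant2q^i$ submodules of colength $i$, so $Q$ has at most that many. Moreover, $Q$ is isomorphic to its Matlis dual, so it has equally many submodules of colength $i$ and of colength $l-i$. The total number is therefore at most $2(l+1)q^{l/2}\leqslant4^l\lvert Q\rvert^{1/2}$. Finally, $q\geqslant p$, because $\Oo/\mathfrak q$ is either $\IF_p$ or contains a primitive $p$\textsuperscript{th} root of unity. Thus $l\leqslant\log_p\lvert Q\rvert$.
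\end{proof}

\begin{lem}\label{lem:Few}
If $p\geqslant2\mu^2$, then the number of isomorphism classes of stably free ideals $M$ with $\mu(M)<\mu$ is at most
\begin{equation*}
p^{p/2}\,\bigl(64\sqrt2\,\mu^3\bigr)^p\,.
\end{equation*}
\end{lem}
\begin{proof}
We regard $\Lambda^\vee$ as a left $\Lambda$-module via $(b\sigma)(a)=\sigma(ab)$. Suppose $y\in M$ and $\lambda\in M^\vee$ are nonzero and satisfy $\lvert\lambda(gy)\rvert<\mu$ for all $g\in G$. The map
\begin{equation*}
\iota\colon M\longrightarrow\Lambda^\vee\,,\qquad\iota(z)(a)\coloneqq\lambda(az)
\end{equation*}
is $\Lambda$-linear and nonzero, hence injective by Lemma~\ref{lem:Basic}\ref{enum:Irreducible}. Put $\sigma\coloneqq\iota(y)$. Then
\begin{equation*}
\Lambda\sigma\subseteq\iota(M)\subseteq\Lambda^\vee\,,
\end{equation*}
and all three lattices have rank $d$. So the isomorphism class of $M$ is determined by $\sigma$ together with an $\Oo$-submodule of the finite module $Q\coloneqq\Lambda^\vee/\Lambda\sigma$.

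We have $\lvert\sigma(g)\rvert<\mu$ for all $g\in G$. Since $\sigma$ is determined by its values on $\mathcal B\subseteq G$, there are at most $(2\mu)^{2p}$ choices for $\sigma$. Products of elements of $\mathcal B$ lie in $G$, so Hadamard's inequality gives
\begin{equation*}
\lvert Q\rvert=\bigl\lvert\det\bigl(\sigma(ab)\bigr)_{a,b\in\mathcal B}\bigr\rvert\leqslant\bigl(\mu\sqrt d\,\bigr)^d\leqslant(2\mu^2p)^p\leqslant p^{2p}\,.
\end{equation*}
By Lemma~\ref{lem:Submodules}, there are at most $16^p(2\mu^2p)^{p/2}$ submodules of $Q$. Multiplying the two bounds proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Lattice}]
For fixed $\mu$, the logarithm of the bound in Lemma~\ref{lem:Many} is $\frac34p\log p+O(p)$, whereas that of the bound in Lemma~\ref{lem:Few} is $\frac12p\log p+O(p)$.
\end{proof}

\section{Families of tori}\label{sec:Tori}

From now on we fix $p$, $G$, and a stably free ideal $M$ as in \ref{par:Order}. After recalling some facts about valuations in \S\ref{subsec:Preliminaries}, we'll construct our varieties in \S\ref{subsec:Construction} and study their valuations in \S\ref{subsec:Valuations}.

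\subsection{Preliminaries on pluricanonical forms}\label{subsec:Preliminaries}

Let $K$ be a function field of transcendence degree $n$. An \emph{$N$-canonical form} is a nonzero element $\Psi\in(\Omega^n_{K/\IC})^{\otimes N}$. For a divisorial valuation $v=\ord_E$, we define the \emph{log discrepancy}
\begin{equation*}
a(v,\Psi)\coloneqq1+\frac{\ord_E(\Psi)}N\,.
\end{equation*}
So $\Psi$ has no pole along $E$ if and only if $a(v,\Psi)\geqslant1$. For rational $c>0$ we put $a(cv,\Psi)\coloneqq c\cdot a(v,\Psi)$. Log discrepancies don't change if $\Psi$ is replaced by a tensor power, and $a(v,\varphi\Psi)=a(v,\Psi)+v(\varphi)/N$ for $\varphi\in K^\times$. The following facts are standard.

\begin{lem}\label{lem:Discrepancy}
Let $v$ be a divisorial valuation of $K$.
\begin{alphanumerate}
\item If $z_1,\dots,z_n\in K$ are algebraically independent, then $a(v,\dlog z_1\wedge\dots\wedge\dlog z_n)\geqslant0$.\label{enum:LogForms}
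\item If $w$ extends $v$ to a finite extension of $K$, then $a(w,\Psi)=a(v,\Psi)$.\label{enum:Hurwitz}
\item If $v$ has a centre of codimension $\geqslant2$ on a smooth model on which $\Psi$ is regular, then $a(v,\Psi)\geqslant2$.\label{enum:Exceptional}
\end{alphanumerate}
\end{lem}
\begin{proof}
Each $\dlog z_i$ has at most a logarithmic pole along $E$, which gives \ref{enum:LogForms}. Part \ref{enum:Hurwitz} is the Riemann--Hurwitz formula: in characteristic $0$, a top form with a simple pole along $E$ pulls back to a top form with a simple pole along every divisor above $E$. Part \ref{enum:Exceptional} holds because the Jacobian of a birational morphism of smooth varieties vanishes along every exceptional divisor.
\end{proof}

\subsection{Construction of the varieties}\label{subsec:Construction}

\begin{defi}\label{def:Admissible}
An \emph{admissible cover} is a Galois cover $B\rightarrow\IP^1$ of smooth connected projective complex curves, with Galois group $G$, such that the following hold:
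\begin{alphanumerate}
\item The genus of $B$ satisfies $2g(B)-2\geqslant\lvert G\rvert$.\label{enum:LargeGenus}
\item For every proper subgroup $H\subsetneq G$, the curve $B/H$ has positive genus.\label{enum:NoRationalSubcover}
\end{alphanumerate}
We denote by $s$ the number of branch points in $\IP^1$. The Riemann--Hurwitz formula gives $2g(B)-2<\lvert G\rvert(s-2)$, so \ref{enum:LargeGenus} implies $s\geqslant4$.
\end{defi}

\begin{lem}\label{lem:CoversExist}
There exist admissible covers with arbitrarily many branch points.
\end{lem}
\begin{proof}
Apply the Riemann existence theorem to the tuple that consists of $m$ copies of the pair $(g,g^{-1})$ for every $g\neq1$ in $G$. If $H$ is a proper subgroup, some $g$ acts non-trivially on $G/H$. So $B/H\rightarrow\IP^1$ has degree at most $\lvert G\rvert$ and at least $2m$ branch points. Its genus therefore tends to infinity with $m$. This includes the case $H=1$.
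\end{proof}

\begin{con}\label{con:X}
Let $B\rightarrow\IP^1$ be an admissible cover. Write $k\coloneqq\IC(\IP^1)=\IC(t)$, where the coordinate $t$ is chosen such that $\infty$ is not a branch point, and put $\wk\coloneqq\IC(B)$. For any $G$-lattice $P$, the group $G$ acts on $\wk[P]$ via $g(bx^y)=g(b)x^{gy}$, and $T_P\coloneqq\Spec\wk[P]^G$ is a torus over $k$ with character lattice $P$. We put
\begin{equation*}
T\coloneqq T_M\,,\qquad k[T]=\wk[M]^G\,,\qquad \wK\coloneqq\wk(M)\,,\qquad K\coloneqq k(T)=\wK^G\,.
\end{equation*}
Finally, we let $X(B,M)$ be a smooth projective complex variety with function field $K$. Its dimension is $d+1=2p-1$.
\end{con}

The next lemma is a standard argument from the theory of tori. The resolution in its proof goes back to Klyachko \cite{Klyachko}; see also \cite[Chapter~2]{Voskresenskii}.

\begin{lem}\label{lem:StablyRational}
The variety $X(B,M)$ is stably rational.
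\end{lem}
\begin{proof}
Let $H\coloneqq\langle-\zeta\rangle\cong C_2\times C_p$. Write $\operatorname{pr}_2$ and $\operatorname{pr}_p$ for the projections from $\IZ[H]$ to $\IZ[C_2]$ and $\IZ[C_p]$, and $N_2$, $N_p$ for the sums of all elements of $C_2$ and $C_p$. Consider the $H$-linear map
\begin{equation*}
\IZ[H]\oplus\IZ\longrightarrow\IZ[C_2]\oplus\IZ[C_p]\,,\qquad(z,m)\longmapsto\Bigl(\operatorname{pr}_2(z)+\tfrac{p+1}2\,mN_2,\ \operatorname{pr}_p(z)+mN_p\Bigr)\,.
\end{equation*}
The augmentations of the two components differ by $m$, and every pair with equal augmentations comes from $\IZ[H]$. Hence the map is surjective. Its kernel is the tensor product of the augmentation ideals of $\IZ[C_2]$ and $\IZ[C_p]$, which is isomorphic to $\Oo$ as an $H$-module. By inducing up to $G$, we get an exact sequence
\begin{equation*}
0\longrightarrow\Lambda\longrightarrow P_1\longrightarrow P_2\longrightarrow0
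\end{equation*}
in which $P_1$ and $P_2$ are permutation lattices.

The tori $T_{P_i}$ are open subsets of affine spaces over $k$. Moreover, $T_{P_1}\rightarrow T_\Lambda$ is a $T_{P_2}$-torsor, which is generically trivial by Hilbert~90. So $T_\Lambda$ is stably rational over $k$. Since $T\times T_\Lambda^r\cong T_\Lambda^{r+1}$ for some $r$, the same is true for $T$. As $k=\IC(t)$, it follows that $K$ is stably rational over $\IC$.
\end{proof}

We'll also need that the construction is stable under rational base change.

\begin{lem}\label{lem:BaseChange}
Let $k_1/k$ be a finite extension such that $k_1\cong\IC(t_1)$. Then $K\otimes_kk_1$ is the function field of $X(B_1,M)$ for an admissible cover $B_1\rightarrow\IP^1$ whose base has function field $k_1$.
\end{lem}
\begin{proof}
By L\"uroth's theorem and Definition~\ref{def:Admissible}\ref{enum:NoRationalSubcover}, we have $\wk\cap k_1=k$. So $\wk\otimes_kk_1$ is a field, and it is Galois over $k_1$ with group $G$. The corresponding curve $B_1$ maps $G$-equivariantly onto $B$. Hence $g(B_1/H)\geqslant g(B/H)$ for all subgroups $H$, and $B_1$ is admissible. The torus attached to $B_1$ is $T\otimes_kk_1$.
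\end{proof}

\subsection{Three kinds of valuations}\label{subsec:Valuations}

\begin{numpar}{Interior, boundary, and vertical valuations.}\label{par:Kinds}
Let $v$ be a divisorial valuation of $K$. We choose an extension to $\wK$, which we also denote by $v$, and define a linear form $\lambda_v\colon M\rightarrow\IQ$ by $\lambda_v(y)\coloneqq v(x^y)$.

If $v$ is non-trivial on $k$, we call it \emph{vertical}. It then lies over a point $b\in\IP^1$. We let $\tau_v\in k$ be a uniformiser at $b$ and put $m_v\coloneqq v(\tau_v)\geqslant1$.

Otherwise $v$ is trivial on $\wk$ as well, and we put $\tau_v\coloneqq t$ and $m_v\coloneqq0$. In this case $\wk$ embeds into the residue field, so the inertia group of $v$ in $G$ is trivial. Hence $v$ is integral on $\wK$ and $\lambda_v\in M^\vee$. We call $v$ a \emph{boundary valuation} if $\lambda_v\neq0$ and an \emph{interior valuation} if $\lambda_v=0$. Since $\wk[M]$ is integral over $k[T]$, the interior valuations are precisely those that have a centre on~$T$.
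\end{numpar}

\begin{numpar}{The invariant volume form.}\label{par:A}
Let $x_1,\dots,x_d$ be the monomials attached to a basis of $M$ and put $\omega\coloneqq\dlog x_1\wedge\dots\wedge\dlog x_d$. By Lemma~\ref{lem:Basic}\ref{enum:Determinant}, this form is $G$-invariant, so it is defined over $K$. For a divisorial valuation $v$ of $K$, we put
\begin{equation*}
A(v)\coloneqq a(v,\omega\wedge\dlog\tau_v)\,.
\end{equation*}
This is an integer, and it is nonnegative by Lemma~\ref{lem:Discrepancy}\ref{enum:LogForms}. By Lemma~\ref{lem:Discrepancy}\ref{enum:Hurwitz}, we may compute it on $\wK$.
\end{numpar}

\begin{lem}\label{lem:Kinds}
Let $v$ be a divisorial valuation of $K$.
\begin{alphanumerate}
\item If $v=\ord_D$ for a prime divisor $D$ on $T$, then $A(v)=1$. All other interior valuations satisfy $A(v)\geqslant2$.\label{enum:Interior}
\item If $v$ is vertical over a branch point of $B\rightarrow\IP^1$ and $m_v=1$, then $A(v)\geqslant1$.\label{enum:Vertical}
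\end{alphanumerate}
\end{lem}
\begin{proof}
Spread $T$ out to a smooth family over an open subset of $\IP^1$, in such a way that $\omega\wedge\dlog t$ is regular and nowhere vanishing on the total space. Then \ref{enum:Interior} follows from Lemma~\ref{lem:Discrepancy}\ref{enum:Exceptional}.

For \ref{enum:Vertical}, let $\widetilde b\in B$ be the centre of $v|_{\wk}$ and let $e\geqslant2$ be its ramification index. A uniformiser at $\widetilde b$ has valuation $1/e\notin\IZ$, so $v$ ramifies in $\wK/K$. Choose $g\neq1$ in its inertia group. Then $\lambda_v$ is $g$-invariant, hence zero by Lemma~\ref{lem:Basic}\ref{enum:FixedPointFree}. Thus $v$ has a centre on the split torus $\Spec\IC[M]$. This centre is fixed pointwise by $g$, because $g$ acts trivially on the residue field of $v$. But the fixed locus $\Spec\IC[M/(g-1)M]$ is finite, so the centre is a closed point. In other words, there are $\xi_1,\dots,\xi_d\in\IC^\times$ such that the functions $z_i\coloneqq x_i-\xi_i$ have positive valuation. We now write
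\begin{equation*}
\omega\wedge\dlog\tau_v=\frac{z_1\cdots z_d}{x_1\cdots x_d}\,\dlog z_1\wedge\dots\wedge\dlog z_d\wedge\dlog\tau_v\,.
\end{equation*}
Lemma~\ref{lem:Discrepancy}\ref{enum:LogForms} shows $A(v)\geqslant\sum v(z_i)>0$. As $A(v)$ is an integer, we're done.
\end{proof}

\section{A pluricanonical form with few poles}\label{sec:Form}

We keep the notation of Construction~\ref{con:X} and write $\mu\coloneqq\mu(M)$. The goal of this section is the following proposition.

\begin{prop}\label{prop:Form}
For every $f\in k[T]\smallsetminus k$ there exists a pluricanonical form $\Psi_f$ of $K$ whose log discrepancies $a(v)\coloneqq a(v,\Psi_f)$ satisfy the following bounds.
\begin{alphanumerate}
\item If $v=\ord_D$ for a prime divisor $D$ on $T$ along which $f$ vanishes, then $a(v)\geqslant1/2$.\label{enum:FormPole}
\item For all other interior valuations, $a(v)\geqslant1$.\label{enum:FormInterior}
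\item For boundary valuations, $a(v)\geqslant\mu/4$.\label{enum:FormBoundary}
\item For vertical valuations, $a(v)\geqslant1$. Over a branch point we even have $a(v)\geqslant3/2-2/s$.\label{enum:FormVertical}
\end{alphanumerate}
In particular, if $\mu\geqslant4$, then $\Psi_f$ has no poles other than those in \ref{enum:FormPole}.
\end{prop}

\begin{numpar}{Battle plan.}
The form $\omega\wedge\dd t$ has simple poles along the toric boundary. We'll remove them by dividing by a fractional power of $f$, which is large at infinity. The danger is that this creates new poles above the singularities of $\{f=0\}$. So we need to bound $v(f)$ in terms of $A(v)$. In \S\ref{subsec:Vertex} we'll prove such a bound for any Laurent polynomial, in terms of the lattice points near a vertex of its Newton polytope. In \S\ref{subsec:Symmetry} we'll use the spread of $M$ to see that the exponent allowed by this bound is large enough to remove the poles at infinity.
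\end{numpar}

\subsection{The estimate at a vertex}\label{subsec:Vertex}

The following lemma rests on the principle that Frobenius splittings bound log discrepancies, due to Hara and Watanabe \cite{HW}. We'll give a direct proof.

\begin{lem}\label{lem:Vertex}
Let $h\in\wk[M]$ have constant term $1$ and suppose that $0$ is a vertex of $\Newt(h)$. Let $c>0$ be a real number such that $c\Newt(h)\cap M=\{0\}$. Then for every $\tau\in\wk\smallsetminus\IC$ and every divisorial valuation $v$ of $\wK$, we have
\begin{equation*}
c\cdot v(h)\leqslant a(v,\omega\wedge\dlog\tau)\,.
\end{equation*}
\end{lem}
\begin{proof}
Put $\eta\coloneqq\omega\wedge\dlog\tau$ and $a\coloneqq a(v,\eta)$, and write $h=\sum h_yx^y$.

\emph{Step~1: Reduction to positive characteristic.} Choose a smooth affine model $U$ of $\wK$ on which $v=\ord_E$ for a smooth prime divisor $E=\{z=0\}$. After shrinking $U$ around the generic point of $E$, we may assume that each of the functions $x_i$, $\tau$, $h$, and each nonzero $h_y$, is a power of $z$ times a unit on $U$. We may also assume that $z^{1-a}\eta$ generates the canonical bundle of $U$. Since $\wk$ has transcendence degree $1$, we have $\dd h_y\wedge\dd\tau=0$ for all $y$.

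These finitely many data and relations are defined over a finitely generated subring $S\subseteq\IC$. After localising $S$, the models of $U$ and $E$ are smooth over $S$ with geometrically irreducible fibres. For every sufficiently large prime $\ell$ there is a homomorphism $S\rightarrow\overline\IF_\ell$. We base change along it and keep the same notation. By our choice of $U$, the integers $v(h)$ and $a$ remain unchanged.

\emph{Step~2: The Cartier operator.} Recall that there is an additive operator $\mathcal C$ on rational top forms of $U$ that kills exact forms, fixes wedge products of logarithmic differentials, preserves regular forms, and satisfies $\mathcal C(\varphi^\ell\theta)=\varphi\,\mathcal C(\theta)$; see \cite[\S7]{Katz}. It follows that
\begin{equation*}
a\bigl(v,\mathcal C(\theta)\bigr)\geqslant\frac{a(v,\theta)}\ell\tag{$*$}
\end{equation*}
whenever $\mathcal C(\theta)\neq0$. Indeed, let $i\coloneqq\lceil a(v,\theta)/\ell\rceil-1$. Then $z^{-\ell i}\theta$ is regular at the generic point of $E$. Hence so is $z^{-i}\mathcal C(\theta)$, which means that $a(v,\mathcal C(\theta))\geqslant i+1$.

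\emph{Step~3: A power of $h$.} Let $m\coloneqq\lfloor c\ell\rfloor$ and write $h^m=\sum b_yx^y$. Each $b_y$ is a polynomial in the coefficients of $h$, so $\dd b_y\wedge\dd\tau=0$. Since $0$ is a vertex of $\Newt(h)$, we have $b_0=1$. All exponents $y$ that occur lie in $m\Newt(h)\subseteq c\ell\Newt(h)$. By our assumption on $c$, none of them lies in $\ell M$, except for $y=0$.

So if $y\neq0$ occurs, then some coordinate $y_i$ is prime to $\ell$. Let $\eta_i$ be obtained from $\eta$ by omitting the factor $\dlog x_i$. Then
\begin{equation*}
\dd(b_yx^y\eta_i)=\pm y_i\,b_yx^y\eta\,,
\end{equation*}
so $b_yx^y\eta$ is exact. We conclude that $\mathcal C(h^m\eta)=\mathcal C(\eta)=\eta$. Now $(*)$ gives
\begin{equation*}
a\geqslant\frac{\lfloor c\ell\rfloor v(h)+a}\ell\,,
\end{equation*}
and the lemma follows by letting $\ell\rightarrow\infty$.
\end{proof}

\subsection{Using the symmetry}\label{subsec:Symmetry}

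\begin{lem}\label{lem:Estimate}
Let $f\in k[T]\smallsetminus k$. There exist a rational number $c>0$, an integer $r\geqslant1$, and an element $\gamma\in k^\times$ such that every divisorial valuation $v$ of $K$ satisfies
\begin{equation*}
c\left(v(f)-\frac{v(\gamma)}r\right)\leqslant
\begin{cases}
A(v)-\mu/2&\text{if $v$ is a boundary valuation,}\\
A(v)&\text{otherwise.}
\end{cases}
\end{equation*}
\end{lem}
\begin{proof}
Write $f=\sum f_yx^y\in\wk[M]$ and $\Delta\coloneqq\Newt(f)$. Since $f$ is $G$-invariant, so is $\Delta$. In particular, $\Delta=-\Delta$. Moreover, $\Delta\neq\{0\}$ because $f\notin k$, so $\Delta$ is full-dimensional by Lemma~\ref{lem:Basic}\ref{enum:Irreducible}. Let $c$ be the smallest positive number for which $2c\Delta$ contains a nonzero point $y_0\in M$. It is rational, since $\Delta$ is a lattice polytope. Let $r$ be the number of vertices of $\Delta$. The vertices sum to zero, so
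\begin{equation*}
\gamma\coloneqq\prod_{u\text{ vertex}}f_ux^u
\end{equation*}
lies in $\wk^\times$. As $G$ permutes the factors, we even have $\gamma\in k^\times$.

Fix a vertex $u$ and put $h\coloneqq f/(f_ux^u)$. Then $\Newt(h)=\Delta-u\subseteq2\Delta$. So Lemma~\ref{lem:Vertex} applies to $h$ with any constant smaller than $c$. Both sides of its conclusion are homogeneous in the valuation, so we may use it for our chosen extension of $v$. Passing to the limit, we obtain
\begin{equation*}
c\bigl(v(f)-v(f_ux^u)\bigr)\leqslant A(v)\,.\tag{$**$}
\end{equation*}
The average of $(**)$ over all vertices is the bound $c(v(f)-v(\gamma)/r)\leqslant A(v)$.

Now let $v$ be a boundary valuation. Then $v(\gamma)=0$ and $v(f_ux^u)=\lambda_v(u)$, where $\lambda_v$ is a nonzero element of $M^\vee$ by \ref{par:Kinds}. The polytope $2c\Delta$ contains $-gy_0$ for all $g\in G$. Hence the minimum of $\lambda_v$ on $2c\Delta$ is at most $-\mu$. So there is a vertex $u$ with $c\lambda_v(u)\leqslant-\mu/2$, and $(**)$ for this vertex gives $c\cdot v(f)\leqslant A(v)-\mu/2$.
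\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Form}]
Let $b_1,\dots,b_s\in\IC$ be the branch points of $B\rightarrow\IP^1$. The $s$-canonical form $(\dd t)^{\otimes s}/\prod(t-b_i)^2$ on $\IP^1$ has a double pole at each $b_i$ and no other zeros or poles. Therefore the form
\begin{equation*}
\Theta\coloneqq\frac{(\omega\wedge\dd t)^{\otimes s}}{\prod_{i=1}^s(t-b_i)^2}
\end{equation*}
satisfies $a(v,\Theta)=A(v)+(1-\beta_v)m_v$, where $\beta_v\coloneqq2/s$ if $v$ is vertical over a branch point and $\beta_v\coloneqq0$ otherwise. Let $c$, $r$, and $\gamma$ be as in Lemma~\ref{lem:Estimate}. Choose $N\geqslant1$ such that $N/s$ and $Nc/(2r)$ are integers, and put
\begin{equation*}
\Psi_f\coloneqq\left(\frac\gamma{f^r}\right)^{Nc/(2r)}\Theta^{\otimes N/s}\,.
\end{equation*}
Then
\begin{equation*}
a(v)=A(v)+(1-\beta_v)m_v-\frac c2\left(v(f)-\frac{v(\gamma)}r\right)\geqslant\frac{A(v)}2+(1-\beta_v)m_v\,,
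\end{equation*}
and for boundary valuations we may add $\mu/4$ to the right-hand side. Since $A(v)\geqslant0$, this proves~\ref{enum:FormBoundary}.

If $v=\ord_D$ for a prime divisor $D$ on $T$, then $A(v)=1$ and we get \ref{enum:FormPole}. If in addition $f$ doesn't vanish along $D$, then $v(f)=v(\gamma)=0$ and so $a(v)=1$. All remaining interior valuations satisfy $A(v)\geqslant2$ by Lemma~\ref{lem:Kinds}\ref{enum:Interior}. This proves \ref{enum:FormInterior}.

Finally, let $v$ be vertical. Away from the branch points, $a(v)\geqslant m_v\geqslant1$. Over a branch point there are two cases. If $m_v=1$, then $A(v)\geqslant1$ by Lemma~\ref{lem:Kinds}\ref{enum:Vertical}, so $a(v)\geqslant3/2-2/s$. If $m_v\geqslant2$, then $a(v)\geqslant2-4/s$. Since $s\geqslant4$, we have $2-4/s\geqslant3/2-2/s\geqslant1$. This proves \ref{enum:FormVertical}.
\end{proof}

\begin{rem}\label{rem:Equation}
Every prime divisor $D$ on $T$ is the zero set of some $f\in k[T]\smallsetminus k$. Indeed, $\wk[M]$ is factorial, so the preimage of $D$ has an equation $f_0\in\wk[M]$, and we can take $f=\prod_{g\in G}g(f_0)$. Thus, if $\mu\geqslant4$, then Proposition~\ref{prop:Form} implies Theorem~\ref{thm:FormIntro}.
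\end{rem}

\section{Proof of the main results}\label{sec:Proofs}

Throughout this section, $B\rightarrow\IP^1$ is an admissible cover and $M$ is a stably free ideal of spread $\mu\geqslant4$. We'll use Proposition~\ref{prop:Form} twice. For a fibration in curves, we'll put the poles of $\Psi_f$ on divisors that miss the generic fibre. For a cover, we'll put them on a branch divisor.

\subsection{Fibrations in curves}

The following argument is a version of the Noether--Fano method of Iskovskikh and Manin \cite{IM}.

\begin{thm}\label{thm:Fibrations}
The fibering genus $g_0$ of $X(B,M)$ satisfies
\begin{equation*}
2g_0-2\geqslant\min\left\{\frac\mu4-1,\ \frac s2-2\right\}\geqslant0\,.
\end{equation*}
In particular, $X(B,M)$ is not ruled.
\end{thm}
\begin{proof}
Let $K_0\subseteq K$ be a subfield of transcendence degree $d$ over $\IC$ that is algebraically closed in $K$. Let $C$ be the smooth projective curve over $K_0$ with function field $K$. Its closed points are divisorial valuations of $K$ that are trivial on $K_0$. By adjunction, every pluricanonical form $\Psi$ of $K$ satisfies
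\begin{equation*}
2g(C)-2=\sum_{v\in C}\deg(v)\bigl(a(v,\Psi)-1\bigr)\,.\tag{$\dagger$}
\end{equation*}

Since $d\geqslant2$, we can choose $\varphi\in K_0$ transcendental over $k$. Write $\varphi=f_0/f_1$ with coprime $f_0,f_1\in\wk[M]$. As $\varphi$ is $G$-invariant, $g(f_i)$ is a unit multiple of $f_i$ for all $g\in G$. So the elements
\begin{equation*}
f\coloneqq\prod_{g\in G}g(f_0)\quad\text{and}\quad f'\coloneqq\prod_{g\in G}g(f_1)
\end{equation*}
of $k[T]$ don't vanish along a common divisor of $T$. Their quotient is $\varphi^{\lvert G\rvert}$, so they aren't both in $k$. After replacing $\varphi$ by $\varphi^{-1}$ if necessary, we may assume $f\notin k$.

Every closed point $v\in C$ satisfies $v(f)=v(f')$, because $f/f'\in K_0$. Hence no closed point of $C$ falls under case \ref{enum:FormPole} of Proposition~\ref{prop:Form}. So for $\Psi=\Psi_f$, all terms in $(\dagger)$ are nonnegative. We distinguish two cases.

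\emph{Case~1: $t\notin K_0$.} Then $t$ is non-constant on $C$, so $t-b$ has a zero on $C$ for each of the $s$ branch points $b$. Such a zero is a vertical valuation over $b$. Therefore $2g(C)-2\geqslant s(1/2-2/s)=s/2-2$.

\emph{Case~2: $t\in K_0$.} Then no closed point of $C$ is vertical. Since $k[T]$ generates $K$, some element of $k[T]$ is non-constant on $C$. Any of its poles is a boundary valuation. Therefore $2g(C)-2\geqslant\mu/4-1$.
\end{proof}

\subsection{Galois covers}

\begin{prop}\label{prop:UnramifiedSheet}
Let $L/K$ be a finite extension such that $L$ is uniruled. Then for every prime divisor $D$ on $T$, at least one extension of $\ord_D$ to $L$ is unramified.
\end{prop}
\begin{proof}
Suppose all of them are ramified. Choose $f$ with zero set $D$, as in Remark~\ref{rem:Equation}. Let $w$ be any divisorial valuation of $L$. Then $w|_K=e\cdot v$ for a divisorial valuation $v$ of $K$, where $e$ is the ramification index. By Lemma~\ref{lem:Discrepancy}\ref{enum:Hurwitz},
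\begin{equation*}
a(w,\Psi_f)=e\cdot a(v,\Psi_f)\,.
\end{equation*}
If $v=\ord_D$, then $e\geqslant2$ and $a(v,\Psi_f)\geqslant1/2$. Otherwise $a(v,\Psi_f)\geqslant1$. So $a(w,\Psi_f)\geqslant1$ in all cases. This means that $\Psi_f$ is a nonzero regular pluricanonical form on any smooth projective model of $L$. But uniruled varieties have no such forms.
\end{proof}

\begin{prop}\label{prop:NoGalois}
Let $L/K$ be a finite Galois extension. If $L$ is uniruled and $k$ is algebraically closed in $L$, then $L=K$.
\end{prop}
\begin{proof}
Let $\Gamma$ be the Galois group. It permutes the extensions of any valuation transitively. So by Proposition~\ref{prop:UnramifiedSheet}, the normalisation $W$ of $T$ in $L$ is unramified over $T$ in codimension $1$. By purity of the branch locus, $W\rightarrow T$ is \'etale. It thus corresponds to a homomorphism $\pi_1(T)\rightarrow\Gamma$.

Since $k$ is algebraically closed in $L$, the variety $W$ is geometrically connected over $k$. Hence the restriction of our homomorphism to the geometric fundamental group
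\begin{equation*}
\pi_1\bigl(T_{\overline k}\bigr)\cong M^\vee\otimes\widehat\IZ(1)
\end{equation*}
is still surjective. In particular, $\Gamma$ is abelian. The restriction is therefore invariant under conjugation by $\pi_1(T)$, so it factors through the coinvariants of $\operatorname{Gal}(\overline k/k)$. This group acts trivially on $\widehat\IZ(1)$, as $\IC\subseteq k$, and it acts on $M^\vee$ through its quotient $G$. By Lemma~\ref{lem:Basic}\ref{enum:Coinvariants} the coinvariants vanish, and so $\Gamma$ is trivial.
\end{proof}

\begin{thm}\label{thm:Main}
Let $L/K$ be a finite extension such that $L$ is rationally connected. Assume that $L/K$ is Galois, or that the Galois group of its Galois closure is nilpotent. Then $L=K\otimes_kk_1$ for a finite extension $k_1\cong\IC(t_1)$ of $k$. Moreover, $L$ is not ruled.
\end{thm}
\begin{proof}
Let $k_1$ be the algebraic closure of $k$ in $L$. It is the function field of a curve that is dominated by a rationally connected variety, so $k_1\cong\IC(t_1)$. By Lemma~\ref{lem:BaseChange}, the subfield $K_1\coloneqq K\otimes_kk_1$ of $L$ is the function field of $X(B_1,M)$ for an admissible cover $B_1$. So all results of this section apply to $K_1/k_1$. In particular, $K_1$ is not ruled by Theorem~\ref{thm:Fibrations}, and it remains to show $L=K_1$.

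Suppose not. We claim that there is an intermediate field $K_1\subsetneq L_1\subseteq L$ that is Galois over $K_1$. If $L/K$ is Galois, we take $L_1=L$. Otherwise, let $H\subsetneq\Gamma_1$ be the subgroups that correspond to $L$ and $K_1$ in the Galois group of the Galois closure of $L/K$. Choose a maximal proper subgroup of $\Gamma_1$ that contains $H$. It is normal because $\Gamma_1$ is nilpotent, and we let $L_1$ be its fixed field.

As a subfield of $L$, the field $L_1$ is rationally connected and hence uniruled. Moreover, $k_1$ is algebraically closed in $L_1$. This contradicts Proposition~\ref{prop:NoGalois}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:MainIntro} and~\ref{thm:GenusIntro}]
Let $g\geqslant0$. By Proposition~\ref{prop:Lattice}, there are a prime $p$ and a stably free ideal $M$ with $\mu(M)\geqslant8g+4$. By Lemma~\ref{lem:CoversExist}, there is an admissible cover $B\rightarrow\IP^1$ with $s\geqslant4g+4$. The variety $X\coloneqq X(B,M)$ is stably rational by Lemma~\ref{lem:StablyRational}. Theorem~\ref{thm:Main} shows that it has the property in Theorem~\ref{thm:MainIntro}. The last assertions of that theorem follow since $\IP^{2p-1}$ is ruled and rationally connected, and field extensions of degree at most $2$ in characteristic $0$ are Galois. Finally, Theorem~\ref{thm:Fibrations} shows that the fibering genus of $X$ is at least $g+1$.
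\end{proof}

\begin{rem}\label{rem:Solvable}
The variety $X(B,M)$ does have a parametrisation whose Galois closure has solvable Galois group. Indeed, any $\Lambda$-linear embedding $M\subseteq\Lambda$ gives an isogeny $T_\Lambda\rightarrow T$ over $k$. The torus $T_\Lambda$ is the Weil restriction of a torus with character lattice $\IZ[\zeta]$ and splitting group $C_{2p}$. That torus is rational by a theorem of Klyachko \cite{Klyachko}, and hence so is $T_\Lambda$. The field $k(T_\Lambda)$ is contained in $\wk(\Lambda)$, which is Galois over $K$ with solvable Galois group $\Hom(\Lambda/M,\IC^\times)\rtimes G$.
\end{rem}

\end{document}
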